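# The $L^p$ spectrum of finite-volume locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a semisimple Lie group $G$. For every $1\le p\le\infty$ we determine the spectrum on $L^p(\Gamma\backslash G)$ of convolution by any smooth, rapidly decreasing function. It is obtained from Langlands' $L^2$ decomposition by thickening each unitary axis to a tube over an explicit polytope. The same holds for adelic quotients. We deduce the exact $L^p$ spectrum of the Laplacian on functions and forms over $\Gamma\backslash G/K$, in every rank, which settles a conjecture of Ji and Weber. We also find the joint $L^p$ spectrum of the spherical algebra and the exact threshold for chaos of the heat semigroup.

## 1. Introduction

Let $G$ be a connected linear semisimple Lie group without compact factors, $X=G/K$ its symmetric space, and $\Gamma\subset G$ a lattice. For $1\le p\le\infty$ put
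$$\delta=|2/p-1|,\qquad \Pi_p=\{1-s^2:\ s\in\mathbb C,\ |\operatorname{Re}s|\le\delta\}.$$
Call a parabolic subgroup $P=N_PA_PM_P$ *rational* if $\Gamma\cap N_P$ is cocompact in $N_P$. The letters $P,Q$ always denote rational parabolic subgroups, and $P=G$ is allowed. They form finitely many $\Gamma$-conjugacy classes. Let $\rho_P=\frac12\sum m_\alpha\alpha$ be the half-sum of the roots of $A_P$ in $N_P$, counted with multiplicity.

### Previous results

Langlands [L] described the spectral theory of $L^2(\Gamma\backslash G)$. For the Laplacian $\Delta_p$ on $L^p(\Gamma\backslash X)$, with $\Gamma$ non-uniform, the following was known.

* Davies, Simon and Taylor [DST] determined the spectrum for real hyperbolic manifolds of finite volume.
* Taylor [T] showed that in general it lies in the union of finitely many eigenvalues and one parabolic region, whose width is set by the real root system.
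* Weber [W] showed that it contains $|\rho_P|^2\Pi_p$ in $\mathbb Q$-rank one.
* In the same setting, Ji and Weber [JW1] showed that Eisenstein series give $L^p$ eigenfunctions for $1<p<2$, and deduced chaotic behaviour of the heat semigroup. They determined the spectrum when $X$ has rank one and for Hilbert modular varieties.
* In higher $\mathbb Q$-rank, Ji and Weber [JW3] showed that the spectrum contains $|\rho_P|^2\Pi_p$ for minimal $P$.

Ji and Weber conjectured that the spectrum always consists of finitely many eigenvalues and finitely many parabolic regions [JW3, Conjecture 3.9]. The known cases listed there are rank one $X$, Hilbert modular varieties, and products of these. Even general $\mathbb Q$-rank one was left as a conjecture [JW2].

For forms, Charalambous and Lu [CL] treated hyperbolic space and gave a general upper bound by one parabolic region. Siasos [S] treated hyperbolic quotients without cusps. Franke's theory of weighted $L^2$ spaces [F] is related: it describes automorphic forms of prescribed growth in terms of Eisenstein series.

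### Results

Define a polytope and a tube by
$$\mathcal C_P=\Big\{\tfrac12\sum_\alpha t_\alpha m_\alpha\alpha:\ -1\le t_\alpha\le1\Big\}\subset\mathfrak a_P^*,\qquad \mathcal T_P=\delta\,\mathcal C_P+i\mathfrak a_P^* .$$
Let $I_P(\lambda)$ be the representation of $G$ induced, with parameter $\lambda\in\mathfrak a^*_{P,\mathbb C}$, from the discrete automorphic $L^2$ spectrum of $M_P$. For $P=G$ it is $L^2_{\rm disc}(\Gamma\backslash G)$.

Let $\mathcal S(G)$ be the space of smooth functions all of whose left and right derivatives decay faster than every exponential of the distance. It contains $C_c^\infty(G)$ and the heat kernels. Write $R(f)u(x)=\int_Gf(g)u(xg)\,dg$.

**Theorem A.** *Let $1\le p\le\infty$, and let $f$ be an element of $\mathcal S(G)$ or a square matrix of such elements. Then*
$$\sigma\big(R(f)\text{ on }L^p(\Gamma\backslash G)\big)=\{0\}\cup\bigcup_P\ \bigcup_{\lambda\in\mathcal T_P}\sigma\big(I_P(\lambda,f)\big).$$
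*The same holds on $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$, for every connected semisimple $\mathbb Q$-group $\mathbf G$ and every $f\in\mathcal S(\mathbf G(\mathbb R))\otimes C_c^\infty(\mathbf G(\mathbb A_{\rm fin}))$.*

No self-adjointness or $K$-invariance is assumed. The adelic case includes Hecke operators composed with archimedean smoothing.

Let $\mathcal A\subset\mathcal S(G)$ be the commutative algebra of bi-$K$-invariant functions. A nonzero character $\chi$ of $\mathcal A$ lies in the *joint $L^p$ spectrum* if, for all $f_1,\dots,f_\ell\in\mathcal A$,
$$\inf\Big\{\sum_i\|R(f_i)u-\chi(f_i)u\|_p:\ u\in L^p(\Gamma\backslash X),\ \|u\|_p=1\Big\}=0 .$$

**Theorem B.** *For $1\le p<2$, the joint $L^p$ spectrum consists exactly of the characters of the $K$-fixed eigenvectors of $\mathcal A$ in the representations $I_P(\lambda)$, $\lambda\in\mathcal T_P$.*

Let $\tau$ be a finite-dimensional unitary representation of $K$. Let $\Delta=-\Omega$, with $\Omega$ the Casimir operator, act on the associated bundle over $\Gamma\backslash X$. On differential forms this is the Hodge Laplacian. For $p<\infty$, $-\Delta_p$ denotes the generator of the heat semigroup on $L^p$, and $\Delta_\infty$ is the adjoint of $\Delta_1$.

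For $P\ne G$, let $b_P$ be the lowest eigenvalue of $-\Omega$ on $(I_P(0)\otimes\tau)^K$; omit $P$ if this space is zero. Thus $[b_P,\infty)$ is the band of continuous $L^2$ spectrum contributed by $P$.

**Theorem C.** *For $1\le p\le\infty$,*
$$\sigma(\Delta_p)=\{L^2\text{ eigenvalues}\}\cup\bigcup_{P\neq G}\{b_P-s^2:\ |\operatorname{Re}s|\le\delta|\rho_P|\}.$$
*If $p<2$, every interior point of each of these regions is an eigenvalue. In particular, on functions,*
$$\sigma(\Delta_p)=\{L^2\text{ eigenvalues}\}\cup\bigcup_{P\ne G}|\rho_P|^2\,\Pi_p .$$

This proves the conjecture of Ji and Weber and identifies the regions. For $SL_n(\mathbb Z)$ with the Killing metric, the scale factors are $(n^3-\sum n_i^3)/24n$, where $n=\sum n_i$ runs over the partitions with at least two parts. For $SL_3(\mathbb Z)$ the regions are $\frac14\Pi_p$ and $\frac13\Pi_p$.

A semigroup is *subspace chaotic* if, on some nonzero closed invariant subspace, it has a dense orbit and dense periodic points.

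**Corollary D.** *Let $\Gamma$ be non-uniform, let $\Delta$ act on functions, and let $1\le p<\infty$. Put $b=\min_{P\neq G}|\rho_P|^2$ and $c_p=4b(p-1)/p^2$.*

1. *If $p\ne1,2$, each region $|\rho_P|^2\Pi_p$ is tangent to the sector $|\arg z|\le\arcsin\delta$, and $\sigma(\Delta_p)$ determines the set of all $|\rho_P|$. In $\mathbb Q$-rank at least two, at least two regions are needed.*
2. *Every $L^2$ eigenfunction with eigenvalue less than $c_p$ lies in $L^p$. On $L^p$ functions of mean zero, $t^{-1}\log\|e^{-t\Delta_p}\|\to-\min(\lambda_1,c_p)$ as $t\to\infty$. Here $\lambda_1\in(0,\infty]$ is the first nonzero $L^2$ eigenvalue.*
3. *For real $c$, the semigroup $e^{-t(\Delta_p-c)}$ is subspace chaotic if and only if $p<2$ and $c>c_p$.*

### Method

The inclusion $\supset$ in Theorem A extends the Eisenstein series argument of [JW1, JW3] to residual data. The main new point is the inclusion $\subset$.

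We treat all exponents $q\in[p,2]$ at once and induct on $P$. Passing from $P$ to a cusp $Q\subset P$ shifts the real part of the spectral parameter by $(2/q-1)(\rho_Q-\rho_P)$, and these shifts stay inside the polytopes. This gives an estimate modulo a compact set, uniformly in $q$. The uniformity lets us raise the integrability of an $L^p$ eigenfunction by fixed steps until it lies in $L^2$, where Langlands' theorem applies.

The induction is in the spirit of the HVZ theorem for $N$-body operators. We also use Wiener's localization argument, exponential weights as in Agmon and Combes–Thomas, and the classical approximation of a function by its constant term.

## 2. Notation and quoted results

### Parabolic subgroups

Up to finite index and finite centre, $\Gamma$ is a product of irreducible lattices. By Margulis' theorem, each non-uniform factor is arithmetic or lies in a group of real rank one. So reduction theory [B, GR] and Langlands' theory [L, OW] apply to $\Gamma$. For arithmetic $\Gamma$, our $P$ are the $\mathbb Q$-parabolic subgroups and $A_P$ is the $\mathbb Q$-split component.

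We take $A_PM_P$ stable under the Cartan involution. The group $M_P$ acts on each root space of $A_P$ with determinant $\pm1$. The group $\Gamma_P=\Gamma\cap P$ lies in $N_PM_P$ and projects to a lattice $\Lambda_P\subset M_P$. For $Q\subset P$ there are orthogonal decompositions
$$\mathfrak a_Q=\mathfrak a_P\oplus\mathfrak a_Q^P,\qquad \rho_Q=\rho_P+\rho_Q^P.$$
Haar measures are normalized so that the usual integration formulas hold without constants.

Put $|g|=d(o,go)$, where $o=eK\in X$. For $x=namk\in N_PA_PM_PK$ put $H_P(x)=\log a$. The projection of $X$ along $N_P$ is 1-Lipschitz. Hence $|a|,|m|\le|x|$ and $|H_P(xg)-H_P(x)|\le|g|$.

The polytope $\mathcal C_P$ is symmetric and depends only on $\mathfrak a_P$. It contains $\rho_P$, and $0$ is an interior point.

**Lemma 2.1.** *(a) If $Q\subset P$, then $\mathcal C_P+[-1,1]\rho_Q^P\subset\mathcal C_Q$.*

*(b) If $\lambda\in\mathcal C_P$, then $\lambda\le\rho_P$ on the closed positive chamber of $\mathfrak a_P$, and $|\lambda|\le|\rho_P|$.*

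*Proof.* (a) Let $\beta$ be a root of $A_P$ in $N_P$. The $A_Q$-roots in its root space, counted with multiplicity, sum to $m_\beta\beta$: both sides agree on $\mathfrak a_P$ and vanish on $\mathfrak a_Q^P$. The remaining roots in $N_Q$ sum to $2\rho_Q^P$.

(b) The first claim is immediate. Each vertex of $\mathcal C_P$ is the half-sum $\rho'$ of the roots that are positive on some chamber of $\mathfrak a_P$. Choose compatible positive systems for $\mathfrak g_{\mathbb C}$ and for the Levi algebra $\mathfrak l_{\mathbb C}$ of $P$. Then $\rho_{\mathfrak g}=\rho_{\mathfrak l}+\rho'$ orthogonally. So $|\rho'|^2=|\rho_{\mathfrak g}|^2-|\rho_{\mathfrak l}|^2$ does not depend on the chamber. ∎

### Induced representations

For $Q\subset P$ put
$$Y_P=\Gamma_PN_PA_P\backslash G,\qquad Y_{P,Q}=\Gamma_QN_PA_P\backslash G,\qquad Z_{P,Q}=\Gamma_QN_QA_P\backslash G .$$
Each carries the measure $dm\,dk$, where $dm$ is the invariant measure on the corresponding quotient of $M_P$. The space $Y_P$ has finite measure, and $Y_G=\Gamma\backslash G$.

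For $\lambda\in\mathfrak a_{P,\mathbb C}^*$, the formula
$$(R_P(\lambda,g)u)(x)=e^{(\lambda+\rho_P)(H_P(xg)-H_P(x))}\,u(xg)$$
defines a representation on $L^q$ of each of the three spaces. Put $\delta_q=2/q-1$. The representation is isometric when $\operatorname{Re}\lambda=\delta_q\rho_P$. Therefore
$$\|R_P(\lambda,g)\|_{q\to q}\le e^{C|g|},\tag{2.1}$$
uniformly for $1\le q\le2$ and bounded $\operatorname{Re}\lambda$. Put $R_P(\lambda,f)=\int f(g)R_P(\lambda,g)\,dg$.

Let $\mathcal H_P\subset L^2(Y_P)$ consist of those $u$ for which $m\mapsto u(mk)$ lies in $L^2_{\rm disc}(\Lambda_P\backslash M_P)$ for almost all $k$. Then $I_P(\lambda)$ is the restriction of $R_P(\lambda)$ to $\mathcal H_P$.

Decomposing the discrete spectrum into irreducible summands $\pi$ gives $\mathcal H_P=\bigoplus_\pi\mathcal H_{P,\pi}$. Each summand is admissible, and $-\Omega$ acts on it by $e_\pi-\langle\lambda,\lambda\rangle$, with $e_\pi$ real and $\langle\cdot,\cdot\rangle$ bilinear. If $\pi$ is spherical, then $e_\pi\ge|\rho_P|^2$, with equality for trivial $\pi$.

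### Langlands' theory

We use the following standard results.

**(L1) Spectral decomposition** [L, Ch. 7], [OW]. There is an isometric embedding
$$L^2(Y_P)\hookrightarrow\bigoplus_{Q\subset P}\int^\oplus_{i(\mathfrak a_Q^P)^*}\mathcal H_Q\,d\mu,$$
with a finite sum, that intertwines $R_P(\lambda)$ with $\bigoplus\int I_Q(\lambda+\mu)\,d\mu$ for every $\lambda$. This is Langlands' theorem for $\Lambda_P\backslash M_P$, followed by induction in stages. Each $I_Q(\mu)$ with $\mu\in i\mathfrak a_Q^*$ is weakly contained in $L^2(\Gamma\backslash G)$.

**(L2) Discreteness** [L], [BG]. Only finitely many summands $\mathcal H_{P,\pi}$ contain a given $K$-type and have $e_\pi$ below a given bound.

It follows that $I_P(\lambda,f)$ is compact. Indeed, for bi-$K$-finite $f$ it has finite rank on each summand, and applying $\Omega$ to $f$ shows that its norm there is $O(|e_\pi|^{-1})$. General $f$ follow by approximation and (2.1).

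**(L3) Eisenstein series** [L], [OW], [BL]. For $K$-finite $\varphi\in\mathcal H_{P,\pi}$, the series
$$E(\varphi,\lambda)(x)=\sum_{\gamma\in\Gamma_P\backslash\Gamma}e^{(\lambda+\rho_P)(H_P(\gamma x))}\varphi(\gamma x)$$
continues to a meromorphic family of automorphic forms. For bi-$K$-finite $f\in C_c^\infty(G)$ we have $R(f)E(\varphi,\lambda)=E(I_P(\lambda,f)\varphi,\lambda)$. On any finite-dimensional space of vectors $\varphi$, the map $E(\cdot,\lambda)$ is injective for generic $\lambda$, because $\varphi$ can then be read off from the constant term along $P$.

**(L4) Growth** [L], [MW, §I.4], [BL, §6]. The cuspidal exponents of $E(\varphi,\lambda)$ along $Q$ belong to a finite list of functions $w(\lambda+\mu)$, where:

* $\mu$ is a cuspidal exponent of $\varphi$ along some $P'\subset P$. By the square-integrability criterion, $\operatorname{Re}\mu$ is a nonpositive combination of the roots in $N_{P'}\cap M_P$.
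* $w:\mathfrak a_{P'}^*\to\mathfrak a_Q^*$ is a Weyl isomorphism taking these roots to roots in $N_Q$.

On a Siegel set for a minimal $P_0$, and for every $\varepsilon>0$,
$$|E(\varphi,\lambda)(x)|\le C\sum_{Q\supset P_0}\sum_{w,\mu}e^{(\operatorname{Re}w(\lambda+\mu)+\rho_Q)(H_Q(x))+\varepsilon|H_Q(x)|},$$
locally uniformly in $\lambda$ off the polar set.

The references [MW] and [BL] are written adelically. The proof of (L4) uses only reduction theory and the Bruhat decomposition, and is the same for any lattice. Facts (L3) and (L4) are needed only for the lower bounds on spectra.

## 3. Three analytic lemmas

Throughout, $f$ is a matrix with entries in $\mathcal S(G)$, functions may be vector-valued, and $1\le q\le2$.

**Lemma 3.1.** *For each $Q$ there is a smooth function $F$ on $\mathfrak a_Q$, with values in the operators on $L^q(Y_Q)$, that has the following properties. The norms of $F$ and its derivatives decay faster than every exponential, uniformly in $q$, and*
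$$R_Q(\mu,f)=\int_{\mathfrak a_Q}e^{\mu(H)}F(H)\,dH.\tag{3.1}$$
*For $P\supset Q$ there is an isometry $L^q(Z_{P,Q})\cong L^q(\mathfrak a_Q^P;L^q(Y_Q))$ under which $R_P(\lambda,f)$ becomes*
$$v\mapsto\int_{\mathfrak a_Q}e^{(\lambda+\delta_q\rho_Q^P)(H)}F(H)\,v(\,\cdot+H^P)\,dH,\tag{3.2}$$
*where $H^P$ is the projection of $H$ to $\mathfrak a_Q^P$.*

*Proof.* For $m\in M_Q$ and $k\in K$ put
$$(F(H)u)(mk)=e^{-\rho_Q(H)}\int_{N_Q\times M_Q\times K}f(k^{-1}ne^Hm'k')\,u(mm'k')\,dn\,dm'\,dk'.$$
We have $|n|+|H|+|m'|\le5|ne^Hm'|$, and right translation by $m'$ is an isometry of $L^q(\Lambda_Q\backslash M_Q)$. Minkowski's inequality then gives the decay of $F$. Derivatives in $H$ produce right derivatives of $f$, so they decay as well.

Substituting $g=k^{-1}ne^Hm'k'$, with $dg=e^{-2\rho_Q(H)}dn\,dH\,dm'\,dk'$, gives (3.1).

In the coordinates $e^Smk$, with $S\in\mathfrak a_Q^P$, the measure on $Z_{P,Q}$ is $e^{-2\rho_Q^P(S)}dS\,dm\,dk$. So
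$$u(e^Smk)=e^{(2/q)\rho_Q^P(S)}\,v(S)(mk)$$
defines an isometry. The same substitution gives (3.2), because $\lambda+\rho_P+\frac2q\rho_Q^P-\rho_Q=\lambda+\delta_q\rho_Q^P$. ∎

Formula (3.1) and integration by parts give:

**(3.3)** *The map $\mu\mapsto R_Q(\mu,f)$ is norm continuous and tends to $0$ at infinity in $\mathcal T_Q$, uniformly in $q$.*

For $y\in Y_P$, let $r(y)$ be the infimum of $|x|$ over all representatives $x\in G$ of $y$. Then $|r(yg)-r(y)|\le|g|$.

**Lemma 3.2.** *Let $T=R_P(\lambda,f)$. There are $A,C>0$ such that $|Tu(y)|\le Ce^{Ar(y)}\|u\|_{L^1(Y_P)}$. The image under $T$ of the unit ball of $L^1(Y_P)$ is locally equicontinuous.*

*Proof.* Put $\Phi(x)=\int_Ge^{-A_0|g|}|u(xg)|\,dg$. For large $A_0$, (2.1) gives $\|\Phi\|_1\le C\|u\|_1$. Also $\Phi(e)\le e^{A_0|x|}\Phi(x)$. Averaging over a compact set of positive measure yields $\Phi(e)\le C\|u\|_1$. Now
$$e^{(\lambda+\rho_P)(H_P(x))}\,Tu(x)=\int_Gf(x^{-1}g)\,e^{(\lambda+\rho_P)(H_P(g))}u(g)\,dg .$$
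For every $A_1$, the function $f(x^{-1}g)$ and its $x$-derivatives are $O(e^{A_1|x|-A_1|g|})$. Taking $A_1$ large proves both claims. ∎

The next lemma is Wiener's localization argument, applied to lower bounds.

**Lemma 3.3.** *Let $z:B\to B'$ be a bounded operator between Banach spaces. Let $\kappa:\mathbb R\to\mathcal L(B,B')$ be $C^1$, with*
$$\int\big((1+|t|)\|\kappa(t)\|+\|\kappa'(t)\|\big)\,dt\le A .$$
*Put $\hat\kappa(\xi)=\int e^{i\xi t}\kappa(t)\,dt$. Suppose that $z-\hat\kappa(\xi)$ is bounded below by $c>0$ for all real $\xi$. Then*
$$Dv=zv-\int\kappa(t)\,v(\cdot+t)\,dt$$
*is bounded below on $L^q(\mathbb R;B)$, by a constant depending only on $A$ and $c$.*

*Proof.* Suppose first that the frequencies of $v$ lie in $[\xi-\varepsilon,\xi+\varepsilon]$. Then $v$ is reproduced by convolution with $e^{i\xi s}\varepsilon\psi(\varepsilon s)$, for a fixed Schwartz function $\psi$. Hence $\|v(\cdot+t)-e^{i\xi t}v\|\le C\varepsilon|t|\,\|v\|$, and so
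$$\|Dv\|\ge(c-CA\varepsilon)\|v\|.$$

Suppose next that $v$ has no frequencies in $[-L,L]$. Convolution with a scalar kernel of $L^1$ norm $O(1/L)$ gives $v_1$ with $v_1'=v$ and $\|v_1\|\le C\|v\|/L$. Letting $\xi\to\infty$ shows that $z$ is bounded below by $c$. Integration by parts now gives
$$\|Dv\|\ge(c-CA/L)\|v\|.$$

Choose $\varepsilon$ and $L$ so that both constants are at least $c/2$. A finite smooth partition of unity in frequency writes any $v$ as $\sum_j\psi_j*v$, with each term of one of the two types. The $\psi_j$ are finite scalar measures depending only on $\varepsilon$ and $L$, and convolution with them commutes with $D$. Thus
$$\|v\|\le\frac2c\sum_j\|\psi_j\|\,\|Dv\|.\qquad∎$$

## 4. Depth in a cusp

Give $G$ a left-invariant, right $K$-invariant Riemannian metric $d_G$. Fix $P$, and let $Q$ be maximal among the rational parabolic subgroups properly contained in $P$. Then $\dim\mathfrak a_Q^P=1$. Put $U=N_Q\cap M_P$ and $\Lambda=\Lambda_P$.

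For $x=namk\in N_PA_PM_PK$ define
$$d_Q(x)=-\log\operatorname{diam}\big((\Lambda\cap U)\backslash Um\big),$$
where $Um\subset G$ has its induced Riemannian metric. This continuous function is left invariant under $\Gamma_QN_QA_P$. For $\gamma\in\Gamma_P$ it satisfies $d_{\gamma Q\gamma^{-1}}(\gamma x)=d_Q(x)$.

**Lemma 4.1.**

*(a) $|d_Q(xg)-d_Q(x)|\le C|g|$.*

*(b) There is $t_0>0$ such that $\{d_Q>t_0\}\subset Y_{P,Q}$ maps injectively to $Y_P$.*

*(c) Let $Q$ run over representatives of the $\Gamma_P$-classes of such subgroups. For every $t$, the images of the sets $\{d_Q>t\}$ cover $Y_P$ outside a compact set.*

*(d) If $d_Q(x)>t$ and $n\in U$, there is $h\in G$ with $d_G(e,h)\le e^{-t}$ such that $nx=xh$ in $Y_P$ and $H_P(xh)=H_P(x)$.*

*Proof.* (a) Write $kg=n'a'm'k'$, so that $|m'|\le|g|$. The $M_P$-component of $xg$ is $mm'$. Right translation $Um\to Umm'$ commutes with $\Lambda\cap U$ and is $e^{C|m'|}$-bi-Lipschitz.

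(b) Suppose that $\gamma\in\Gamma_P$ and $d_Q(x),d_Q(\gamma x)>t_0$. Put $Q'=\gamma^{-1}Q\gamma$ and $U'=N_{Q'}\cap M_P$. Then $d_{Q'}(x)>t_0$.

The fundamental group of a compact Riemannian manifold is generated by loops of length at most twice the diameter. So $\Lambda\cap U$ and $\Lambda\cap U'$ are generated by elements $\eta$ with $d_G(e,m^{-1}\eta m)\le2e^{-t_0}$. By the Zassenhaus lemma [R, Theorem 8.16], the elements of a discrete subgroup that lie in a certain fixed neighbourhood of $e$ generate a nilpotent group. Hence, for large $t_0$, the groups $\Lambda\cap U$ and $\Lambda\cap U'$ together generate a nilpotent group.

These lattices are Zariski dense in $U$ and $U'$. The algebraic group generated by $U$ and $U'$ is therefore connected and nilpotent. It is generated by unipotent elements, so it is unipotent. It normalizes $N_P$. Consequently $N_Q$ and $N_{Q'}$ lie in a common Borel subgroup of $G_{\mathbb C}$.

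A Borel subgroup containing the unipotent radical of a parabolic subgroup lies in that parabolic subgroup, as one sees by comparing roots for a common maximal torus. Thus $Q_{\mathbb C}$ and $Q'_{\mathbb C}$ are conjugate and contain a common Borel subgroup. They are therefore equal. Since $Q$ is its own normalizer, $\gamma\in\Gamma_Q$.

(c) By reduction theory, $\Lambda\backslash M_P$ is covered by finitely many Siegel sets. Each consists of points $\omega e^Hk$, where $\omega$ lies in a compact subset of $P_0\cap M_P$ for a minimal $P_0\subset P$, and the simple roots are bounded below on $H\in\mathfrak a_{P_0}^P$.

If a sequence leaves every compact set, then along a subsequence $\alpha(H)\to\infty$ for some simple root $\alpha$. Let $Q\supset P_0$ be the corresponding maximal parabolic subgroup of $P$. Every root in $U$ involves $\alpha$, so $\operatorname{Ad}(e^{-H}\omega^{-1})\to0$ on the Lie algebra of $U$. Hence $d_Q\to\infty$ along the subsequence.

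(d) By the definition of the diameter, $nm=\eta mh_0$ with $\eta\in\Lambda\cap U$, $h_0\in M_P$ and $d_G(e,h_0)\le e^{-t}$. Take $h=k^{-1}h_0k$. ∎

For a function $u$ on $Y_P$, let $u_Q(x)$ be the average of $u(nx)$ over $n\in(\Lambda\cap U)\backslash U$. This constant term is a function on $Z_{P,Q}$, and the map $u\mapsto u_Q$ commutes with $R_P(\lambda,g)$. For $t\ge t_0$, Jensen's inequality and (b) give
$$\|1_{d_Q>t}\,u_Q\|_{L^q(Z_{P,Q})}\le\|1_{d_Q>t}\,u\|_{L^q(Y_{P,Q})}\le\|u\|_{L^q(Y_P)}.\tag{4.1}$$
Pullback from $Z_{P,Q}$ to $Y_{P,Q}$ preserves $L^q$ norms.

## 5. The main estimate

We allow rectangular systems because Theorem B needs them.

**Proposition 5.1.** *Let $1\le p\le2$. Let $z$ be an injective constant matrix, and $f$ a matrix of the same size over $\mathcal S(G)$. Assume that $z-I_P(\lambda,f)$ is injective for every $P$ and every $\lambda\in\mathcal T_P$. Then for every $P$ there is $c>0$ such that*
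$$\|(z-R_P(\lambda,f))u\|_{L^q(Y_P)}\ge c\,\|u\|_{L^q(Y_P)}$$
*for all $\lambda\in\mathcal T_P$, all $q\in[p,2]$ and all $u\in L^q(Y_P)$.*

*Proof.* We induct on $\dim P$, so assume the conclusion for all $Q\subsetneq P$. By (3.3), it suffices to fix $\lambda\in\mathcal T_P$ and find $c$ independent of $q$.

Write $R_g=R_P(\lambda,g)$, $T=R_P(\lambda,f)$ and $D=z-T$. Let $z^-$ be a left inverse of $z$, so that
$$u=z^-(Tu+Du).\tag{5.1}$$
All constants below are independent of $q\in[p,2]$.

**Step 1: $D$ is injective on $L^2(Y_P)$.**

Use (L1). If $Du=0$, then almost every component of $u$ lies in the kernel of $z-I_Q(\lambda+\mu,f)$, where $Q\subset P$ and $\mu$ is imaginary. By Lemma 2.1(a), $\lambda+\mu\in\mathcal T_Q$. These kernels vanish by hypothesis, so $u=0$.

**Step 2: there is a compact set $\mathcal K\subset Y_P$, independent of $q$, such that**
$$\|u\|_q\le C\big(\|Du\|_q+\|1_{\mathcal K}u\|_q\big).\tag{5.2}$$

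If $P$ is minimal, take $\mathcal K=Y_P$. Otherwise let $Q$ be as in Section 4.

By Lemma 3.1, $D$ acts on $L^q(Z_{P,Q})$ as a convolution operator on the line $\mathfrak a_Q^P$. Its symbol is
$$z-R_Q(\lambda+\delta_q\rho_Q^P+i\xi,f),\qquad\xi\in(\mathfrak a_Q^P)^*.$$
Since $0\le\delta_q\le\delta$, Lemma 2.1(a) shows that these parameters lie in $\mathcal T_Q$. The induction hypothesis and Lemma 3.3 give
$$\|v\|_{L^q(Z_{P,Q})}\le C\|Dv\|_{L^q(Z_{P,Q})}.\tag{5.3}$$

We transfer this estimate to $Y_P$. Let $t\ge t_0$ and put $\chi=\chi_0(d_Q/t)$, where $\chi_0$ is $0$ on $(-\infty,1]$, is $1$ on $[2,\infty)$, and is linear in between. Put $Ju=\chi u_Q$. By (4.1), $J:L^q(Y_P)\to L^q(Z_{P,Q})$ has norm at most $1$. The constants in the rest of this step do not depend on $t$.

We have $(R_gJ-JR_g)u=(\chi(\cdot\,g)-\chi)\,R_gu_Q$. By Lemma 4.1(a), its modulus is at most
$$\frac{C|g|}{t}\Big(1_{d_Q>t}\,|(R_gu)_Q|+|R_g(1_{d_Q>t}\,u_Q)|\Big).$$
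Integrate against $f$ and use (2.1) and (4.1). This gives $\|DJ-JD\|\le C/t$. By (5.3),
$$\|\chi u_Q\|_{L^q(Z_{P,Q})}\le C\|Du\|_q+Ct^{-1}\|u\|_q.\tag{5.4}$$

Next we compare $u$ with $u_Q$. Let $d_Q(x)>t$ and $n\in U$, and take $h$ from Lemma 4.1(d). Then
$$Tu(nx)-Tu(x)=\int_G\big(f(h^{-1}g)-f(g)\big)(R_gu)(x)\,dg .$$
For every $A$ we have $|f(h^{-1}g)-f(g)|\le C_Ae^{-t}e^{-A|g|}$. Averaging over $n$, and using (2.1) and (4.1), we obtain
$$\|\chi(Tu-(Tu)_Q)\|_{L^q(Y_{P,Q})}\le Ce^{-t}\|u\|_q .$$
By (5.1) and (4.1), it follows that
$$\|\chi(u-u_Q)\|_{L^q(Y_{P,Q})}\le C\|Du\|_q+Ce^{-t}\|u\|_q.\tag{5.5}$$

By (5.4) and (5.5), the $L^q$ norm of $u$ over the image of $\{d_Q>2t\}$ is at most $C\|Du\|_q+Ct^{-1}\|u\|_q$. Sum over the finitely many classes of $Q$ and apply Lemma 4.1(c). This gives a compact set $\mathcal K_t$ with
$$\|u\|_q\le\|1_{\mathcal K_t}u\|_q+C\|Du\|_q+Ct^{-1}\|u\|_q .$$
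Choosing $t$ large proves (5.2).

**Step 3: $D$ is injective on $L^p(Y_P)$.**

Suppose that $Du=0$ and $u\in L^q$ for some $q\in[p,2]$. For $0<\varepsilon\le1$ and $L>0$, consider the bounded weight $\theta=e^{\varepsilon\min(r,L)}$. It satisfies
$$|\theta(xg)-\theta(x)|\le\varepsilon|g|e^{|g|}\,\theta(xg).$$
Hence
$$\|D(\theta u)\|_q=\|[T,\theta]u\|_q\le C\varepsilon\|\theta u\|_q,$$
with $C$ independent of $L$. Apply (5.2) to $\theta u$. For a small $\varepsilon$, *independent of $q$ and $L$*, we get $\|\theta u\|_q\le C\|1_{\mathcal K}\theta u\|_q$. Letting $L\to\infty$ shows that $e^{\varepsilon r}u\in L^q$.

By (5.1) and Lemma 3.2, $|u|\le C_ue^{Ar}$. With $\eta=\varepsilon/A$ we conclude that
$$\int|u|^{q+\eta}\le C_u^\eta\int|u|^qe^{\varepsilon r}<\infty .$$
The gain $\eta>0$ does not depend on $q$, and $Y_P$ has finite measure. Starting from $q=p$, finitely many repetitions give $u\in L^2(Y_P)$. By Step 1, $u=0$.

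**Step 4: conclusion.**

Suppose there are $q_j\in[p,2]$ and $u_j$ with $\|u_j\|_{q_j}=1$ and $\|Du_j\|_{q_j}\to0$. Put $v_j=z^-Tu_j$. By (5.1), $\|u_j-v_j\|_{q_j}\to0$.

The $u_j$ are bounded in $L^1$. By Lemma 3.2, $|v_j|\le Ce^{Ar}$, and a subsequence of $(v_j)$ converges locally uniformly to a function $u$. Fatou's lemma gives $u\in L^p$. By (5.2), $\|1_{\mathcal K}v_j\|_{q_j}$ is bounded away from zero for large $j$, so $u\ne0$.

Dominated convergence gives $Dv_j\to Du$ pointwise. On the other hand, $Dv_j=Du_j+D(v_j-u_j)\to0$ in $L^1$. So $Du=0$, contradicting Step 3. ∎

## 6. Proofs of Theorems A and B for lattices

**Lemma 6.1.** *Let $1\le p<2$, and let $\varphi\in\mathcal H_{P,\pi}$ be $K$-finite. On the interior of $\mathcal T_P$, off its polar set, $E(\varphi,\cdot)$ is holomorphic with values in $L^p(\Gamma\backslash G)$.*

*Proof.* For $P=G$ this only says that $L^2\subset L^p$. Otherwise let $\operatorname{Re}\lambda\in\delta'\mathcal C_P$ with $0\le\delta'<\delta$, and use the notation of (L4).

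By Lemma 2.1(a), $w\operatorname{Re}\lambda\in\delta'w\mathcal C_{P'}=\delta'\mathcal C_Q$. Also $\operatorname{Re}w\mu\le0$ on the positive chamber of $\mathfrak a_Q$. The positive chamber of $\mathfrak a_{P_0}$ projects into that of $\mathfrak a_Q$. So, on the positive chamber of $\mathfrak a_{P_0}$, Lemma 2.1(b) gives
$$\operatorname{Re}w(\lambda+\mu)+\rho_Q\le(1+\delta')\rho_Q\le(1+\delta')\rho_{P_0}.$$
On a Siegel set, $H=H_{P_0}(x)$ lies in a translate of this chamber. Hence, locally uniformly in $\lambda$,
$$|E(\varphi,\lambda)(x)|\le Ce^{(1+\delta')\rho_{P_0}(H)+\varepsilon|H|}.$$
The measure has density $e^{-2\rho_{P_0}(H)}$, and $p(1+\delta')<2$. So the majorant is in $L^p$ for small $\varepsilon$. Holomorphy follows by dominated convergence. ∎

For these $\lambda$, the intertwining identity in (L3) extends by continuity to bi-$K$-finite $f\in\mathcal S(G)$.

**Proof of Theorem A.** The adjoint of $R(f)$ is $R(f^*)$, where $f^*(g)=f(g^{-1})^*$. Also $I_P(\lambda,f)^*=I_P(-\bar\lambda,f^*)$, and $\mathcal T_P$ is stable under $\lambda\mapsto-\bar\lambda$. By duality we may assume $p\le2$. The range of $R(f)$ consists of continuous functions, so $0$ is in the spectrum.

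*The inclusion $\subset$.* Let $z$ lie outside the right-hand side. By Proposition 5.1 with $P=G$, the operator $z-R(f)$ is bounded below on $L^p$. By (3.3), the inverses of $z-I_Q(\mu,f)$, for $\mu$ imaginary, are uniformly bounded. So $z-R(f)$ is invertible on $L^2(\Gamma\backslash G)$, which by (L1) is a direct summand of the unitary direct integral. Its range in $L^p$ is therefore closed and contains the dense subspace $L^2$. Hence it is invertible on $L^p$.

*The inclusion $\supset$.* For $p=2$ this follows from the weak containment in (L1). Let $p<2$, $\lambda\in\mathcal T_P$ and $0\ne z\in\sigma(I_P(\lambda,f))$. By compactness, $z$ is an eigenvalue on some $\mathcal H_{P,\pi}$.

Choose smooth, compactly supported, bi-$K$-finite $f_j$ with $\int|f_j-f|\,e^{A|g|}dg\to0$, where $A$ is large. On $\mathcal H_{P,\pi}$, the operators $I_P(\cdot,f_j)$ have range in a finite-dimensional space $V_j$ of $K$-finite vectors. Choose $\lambda_j\to\lambda$ in the interior of $\mathcal T_P$ such that $E(\cdot,\lambda_j)$ is regular and injective on $V_j$.

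Then $I_P(\lambda_j,f_j)\to I_P(\lambda,f)$ in norm. Nonzero eigenvalues of compact operators persist under perturbation, so there are eigenvalues $z_j\to z$ with eigenvectors $\varphi_j\in V_j$. By Lemma 6.1, $E(\varphi_j,\lambda_j)$ is a nonzero $L^p$ eigenfunction of $R(f_j)$ with eigenvalue $z_j$. Thus $z-R(f)$ is the norm limit of the non-invertible operators $z_j-R(f_j)$, and is itself non-invertible. ∎

**Proof of Theorem B.** For spherical $\pi$, let $\chi_{\pi,\lambda}$ be the character of $\mathcal A$ on the line $\mathcal H_{P,\pi}^K$. For generic $\lambda$ in the interior of $\mathcal T_P$, Lemma 6.1 gives a joint $L^p$ eigenfunction with this character. The defining condition of the joint spectrum is closed under pointwise limits. So $\chi_{\pi,\lambda}$ belongs to it for all $\lambda\in\mathcal T_P$.

Conversely, let $\chi$ differ from all these characters, and choose $f_0\in\mathcal A$ with $\chi(f_0)=1$. Consider the triples $(P,\pi,\lambda)$, with $P$ taken up to conjugacy, such that $\lambda\in\mathcal T_P$ and $\chi_{\pi,\lambda}(f_0)=1$. By (3.3) and the compactness of $I_P(\lambda,f_0)$, they involve finitely many $\pi$ and a compact set of $\lambda$. So finitely many elements $f_1,\dots,f_\ell\in\mathcal A$ distinguish all the corresponding characters from $\chi$.

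Take the columns $z=(\chi(f_i))_{i=0}^\ell$ and $f=(f_i)_{i=0}^\ell$. A vector in the kernel of $z-I_P(\lambda,f)$ is $K$-fixed, by the row $i=0$. Each of its $\pi$-components vanishes, by the choice of the $f_i$. Proposition 5.1 now shows that $z-R(f)$ is bounded below on $L^p$. So $\chi$ is not in the joint spectrum. ∎

## 7. Laplacians and heat dynamics

**Proof of Theorem C.** By duality assume $p<\infty$. The heat operator is $R(h_t)$, with $h_t\in\mathcal S(G)\otimes\operatorname{End}(\tau)$ [BM, §2]. It vanishes on the natural complement of the space of sections $(L^p(\Gamma\backslash G)\otimes\tau)^K$. On $\mathcal H_{P,\pi}\otimes\tau$, the operator $I_P(\lambda,h_t)$ is $e^{-t(e_\pi-\langle\lambda,\lambda\rangle)}$ times the projection onto the $K$-invariants.

Put
$$\Sigma=\bigcup_P\{e_\pi-\langle\lambda,\lambda\rangle:\ \lambda\in\mathcal T_P,\ (\mathcal H_{P,\pi}\otimes\tau)^K\ne0\}.$$
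Theorem A gives $\sigma(e^{-t\Delta_p})\setminus\{0\}=e^{-t\Sigma}$.

We first compute $\Sigma$. The term $P=G$ gives the $L^2$ eigenvalues. Let $P\neq G$ and $a=\delta|\rho_P|$. If $a=0$, the term is $[b_P,\infty)$. If $a>0$, then
$$\{b_P-s^2:|\operatorname{Re}s|\le a\}=\{x+iy:\ x\ge b_P-a^2+y^2/(4a^2)\}.$$
The parameters $\lambda=s\rho_P/|\rho_P|$, with $e_\pi=b_P$, fill this region. Conversely, let $\lambda=\xi+i\eta\in\mathcal T_P$. Then $|\xi|\le a$ by Lemma 2.1(b). So $x+iy=e_\pi-\langle\lambda,\lambda\rangle$ satisfies $x\ge b_P-a^2+|\eta|^2$ and $|y|\le2a|\eta|$, and lies in the region. Hence $\Sigma$ is the set in the theorem.

The heat semigroup is norm continuous for $t>0$, because $t\mapsto h_t$ is continuous in $L^1$. The spectral mapping theorem for such semigroups [EN, IV.3.10] gives
$$e^{-t\sigma(\Delta_p)}=e^{-t\Sigma}\qquad\text{for all }t>0 .$$
Thus $\sigma(\Delta_p)$ and $\Sigma$ agree modulo $(2\pi i/t)\mathbb Z$. Each vertical line meets $\Sigma$ in a bounded set. Letting $t\to0$ gives first $\sigma(\Delta_p)\subset\Sigma$, and then equality.

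Finally let $p<2$. An interior point of the $P$-region has the form $b_P-\langle\lambda_0,\lambda_0\rangle$, with $\lambda_0$ interior to $\mathcal T_P$. Take $0\ne\varphi\in(\mathcal H_{P,\pi}\otimes\tau)^K$ with $e_\pi=b_P$. Choose a complex line through $\lambda_0$ on which $E(\varphi,\cdot)$ is meromorphic and not identically zero.

The first nonzero Laurent coefficient at $\lambda_0$ is a Cauchy integral over a small circle, so it lies in $L^p$ by Lemma 6.1. Compare leading coefficients in
$$e^{-t\Delta_p}E(\varphi,\lambda)=e^{-t(b_P-\langle\lambda,\lambda\rangle)}E(\varphi,\lambda).$$
This shows that the coefficient is the required eigenfunction. ∎

**Proof of Corollary D.**

(1) The boundary of $\Pi_p$ is the curve $1-\delta^2+\eta^2-2i\delta\eta$, $\eta\in\mathbb R$. It lies in the sector and touches the boundary rays exactly when $\eta^2=1-\delta^2$. So the nonzero points of $\sigma(\Delta_p)$ on these rays have precisely the moduli $2\sqrt{1-\delta^2}\,|\rho_P|^2$, for $P\ne G$. For the last claim, note that $|\rho_Q|>|\rho_P|$ when $Q\subsetneq P$.

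(2) The least real part in the union of the regions is $(1-\delta^2)b=c_p$. So an $L^2$ eigenvalue below $c_p$ is isolated in $\sigma(\Delta_p)$. Since $c_p$ is the same for conjugate exponents, first let $p\le2$.

The $L^p$ resolvent extends the $L^2$ resolvent. Hence the Riesz projection extends the finite-rank orthogonal projection onto the eigenspace. Pairing with each eigenfunction is then bounded on $L^p$, so the eigenfunctions lie in the dual space. This proves the first claim.

For $p>1$, the Riesz projection at $0$ is the mean, so the spectrum on functions of mean zero is $\sigma(\Delta_p)\setminus\{0\}$. For $p=1$ that spectrum contains $0$, as a limit of other points, and $c_1=0$. The decay rate now follows from spectral mapping and the spectral radius formula. The case $p>2$ follows by duality.

(3) Suppose that $p\ge2$ or $c\le c_p$. Then $\Delta_p$ has no non-real eigenvalue with real part $c$. In the first case this holds because $L^p\subset L^2$, and in the second by Theorem C.

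The nonzero Fourier coefficients of a periodic orbit are eigenvectors with eigenvalues in $c+i\mathbb R$. So every periodic point is fixed. On a subspace where periodic points are dense, the semigroup is therefore the identity and has no dense orbit.

Now suppose that $p<2$ and $c>c_p$. We follow [JW1]. Choose $P$ with $|\rho_P|^2=b$. Choose a unit vector $\xi\in\mathfrak a_P^*$ close to $\rho_P/|\rho_P|$ such that $s\mapsto E(1,s\xi)$ is meromorphic and not identically zero. If $\xi$ is close enough, the values $z=b-s^2$ with $s\xi$ interior to $\mathcal T_P$ cover a segment of the line $\operatorname{Re}z=c$.

On a small disc about a generic point of this segment, $z\mapsto E(1,s(z)\xi)$ is a nonzero holomorphic $L^p$-valued family of eigenfunctions with eigenvalue $z$. The existence of such a family implies subspace chaos, by [BaM, Criterion 3.3]. ∎

## 8. The adelic case of Theorem A

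Let $G=\mathbf G(\mathbb A)$ and $\Gamma=\mathbf G(\mathbb Q)$, and let $K=K_\infty K_{\rm fin}$ be a maximal compact subgroup in good position. Use the standard parabolic subgroups, with $M_P=\mathbf M_P(\mathbb A)^1$ and $\Lambda_P=\mathbf M_P(\mathbb Q)$. Facts (L1)–(L4) hold in this setting [MW, BL, BG].

Choose an open normal subgroup $K'\subset K_{\rm fin}$ under which $f$ is bi-invariant. The operators defined by $f$ vanish on the kernel of averaging over $K'$, so we may work with $K'$-invariant functions.

Let $|g|$ be the logarithm of a symmetric, bi-$K$-invariant height, plus a constant that makes it positive and subadditive [MW, I.2.2]. The inequalities for $|g|$ used above then hold up to constants, and $\int e^{-A|g|}dg<\infty$ for large $A$. With this convention, the only part of the proof that changes is the definition of $d_Q$.

Let $\mathbf U=\mathbf N_Q\cap\mathbf M_P$. For $m=m_\infty m_{\rm fin}\in M_P$ put $\Lambda_m=\mathbf M_P(\mathbb Q)\cap m_{\rm fin}K'm_{\rm fin}^{-1}$, a discrete subgroup of $\mathbf M_P(\mathbb R)$. Define
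$$d_Q(namk)=-\log\operatorname{diam}\big((\Lambda_m\cap\mathbf U(\mathbb R))\backslash\mathbf U(\mathbb R)m_\infty\big).$$
By strong approximation for $\mathbf U$, this nilmanifold is the image of $\mathbf U(\mathbb A)m$ in $\mathbf U(\mathbb Q)\backslash M_P/(K'\cap M_P)$. So $d_Q$ has the required invariance. We check the four parts of Lemma 4.1.

* **(a)** This is used only for $g\in\operatorname{supp}f$, where $g_{\rm fin}$ lies in a fixed compact set. Then $\Lambda_m$ is replaced by a commensurable group, with bounded indices. Passing to a cover of bounded degree changes the diameter by a bounded factor. The archimedean component is handled as before.
* **(b)** Apply the same proof to $\Lambda_m$. The Zassenhaus neighbourhood does not depend on the discrete subgroup.
* **(c)** The finite part of an adelic Siegel set is compact, so only finitely many groups $\Lambda_m$ occur on it. The same proof applies.
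* **(d)** By the description of the nilmanifold, this holds in $Y_P/K'$ with $h\in\mathbf G(\mathbb R)$. It is applied only to the $K'$-invariant function $Tu$.

Hence the proofs of Proposition 5.1 and Theorem A apply. ∎

## References

[B] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.

[BaM] J. Banasiak, M. Moszyński, A generalization of Desch–Schappacher–Webb criteria for chaos, *Discrete Contin. Dyn. Syst.* 12 (2005).

[BG] A. Borel, H. Garland, Laplacian and the discrete spectrum of an arithmetic group, *Duke Math. J.* 50 (1983).

[BL] J. Bernstein, E. Lapid, On the meromorphic continuation of Eisenstein series, arXiv:1911.02342.

[BM] D. Barbasch, H. Moscovici, $L^2$-index and the Selberg trace formula, *J. Funct. Anal.* 53 (1983).

[CL] N. Charalambous, Z. Lu, $L^p$-spectral theory for the Laplacian on forms, arXiv:2401.02136.

[DST] E. B. Davies, B. Simon, M. Taylor, $L^p$ spectral theory of Kleinian groups, *J. Funct. Anal.* 78 (1988).

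[EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[F] J. Franke, Harmonic analysis in weighted $L_2$-spaces, *Ann. Sci. École Norm. Sup.* 31 (1998).

[GR] H. Garland, M. S. Raghunathan, Fundamental domains for lattices in ($\mathbb R$-)rank 1 semisimple Lie groups, *Ann. of Math.* 92 (1970).

[JW1] L. Ji, A. Weber, $L^p$ spectral theory and heat dynamics of locally symmetric spaces, arXiv:0810.0209.

[JW2] L. Ji, A. Weber, Pointwise bounds for $L^2$ eigenfunctions on locally symmetric spaces, arXiv:1005.2980.

[JW3] L. Ji, A. Weber, $L^p$ spectrum and heat dynamics of locally symmetric spaces of higher rank, arXiv:1005.2988.

[L] R. P. Langlands, *On the Functional Equations Satisfied by Eisenstein Series*, Lecture Notes in Math. 544, Springer, 1976.

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge Univ. Press, 1995.

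[OW] M. S. Osborne, G. Warner, *The Theory of Eisenstein Systems*, Academic Press, 1981.

[R] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[S] P. Siasos, The $L^p$-spectrum of the Laplacian on forms over warped products and Kleinian groups, arXiv:2403.15888.

[T] M. Taylor, $L^p$-estimates on functions of the Laplace operator, *Duke Math. J.* 58 (1989).

[W] A. Weber, $L^p$-spectral theory of locally symmetric spaces with $\mathbb Q$-rank one, arXiv:0707.2477.
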